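\documentclass{amsart}

\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\SG}{\mathfrak{S}}
\newcommand{\NC}{\mathcal{N}}
\DeclareMathOperator{\Res}{Res}
\newcommand{\hypo}[1]{\medskip\begin{center}\fbox{\parbox{0.75\textwidth}{{\bf Hypothesis.} {\it #1}}}\end{center}\medskip}

\title[Prescribing the number of nodes]{Symmetric groups and singular hypersurfaces.\\ Prescribing the number of nodes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every integer between $0$ and $\frac{7}{16}d^3-8d^{5/2}$ is the number of nodes of some nodal surface of degree $d$ in $\PP^3$. Asymptotically, this fills $63/64$ of the range allowed by Miyaoka's inequality. We prove similar existence theorems for collections of singularities of type $A_j$ on surfaces, and for nodes in any dimension.
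\end{abstract}

\maketitle

\section{Introduction}

Let $\NC_n(d)$ be the set of integers $\delta\ge 0$ such that some hypersurface of degree $d$ in $\PP^n(\CC)$ has $\delta$ nodes and no other singular point, and let $\mu_n(d)$ be its largest element. Severi~\cite{severi} showed that $\NC_2(d)$ is the whole interval from $0$ to $\mu_2(d)$, because the nodes of a plane curve can be smoothed one at a time. For $n\ge 3$ and $d$ large this reason disappears. A hypersurface may then have many more nodes than its equation has coefficients, and an example with $\delta$ nodes does not provide one with $\delta-1$ nodes. We are concerned here with the resulting existence problem (see~\cite{greuel-shustin} for a survey), in the following three forms:
\begin{itemize}
\item[(a)] Which numbers of nodes occur on surfaces of degree $d$?
\item[(b)] Which collections of singularities of type $A_j$ occur on these surfaces?
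\item[(c)] Which numbers of nodes occur in higher dimension?
\end{itemize}

Question~(a) has a complete answer in small degree. For sextics, all the numbers up to $64$ were obtained by Catanese and Ceresa~\cite{catanese-ceresa}, and the maximum is $65$ by~\cite{barth} and~\cite{jaffe-ruberman}. In large degree, the closest earlier work is that of Shustin and Westenberger~\cite{shustin-westenberger} (see~\cite{westenberger} for the real case). Using patchworking, they realize collections of simple singularities of given types with total Milnor number up to $(1/n!-o(1))\,d^n$. Their singularities impose independent conditions, and under this requirement the constant $1/n!$ is optimal. Beyond it, the known constructions aim at making the number of singular points as large as possible: this is the case for Chmutov's hypersurfaces built from Chebyshev polynomials~\cite{agv}, for his surfaces with $\frac{5}{12}d^3+O(d^2)$ nodes~\cite{chmutov} and for Labs' surfaces with many points of type $A_j$~\cite{labs}.

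Our subject is the whole set $\NC_n(d)$ rather than its largest element, and the new point in the statements below is that no value is skipped. As in~\cite{chmutov} and~\cite{labs}, singular points are produced by coincidences between critical values. We set aside $O(\sqrt d)$ critical points, and we choose their values so that they create exactly the number of coincidences which is missing.

The paper is organized in the following way. Section~\ref{sec:prelim} contains three lemmas on critical values. In Section~\ref{sec:sym}, we attach to a rational function a hypersurface of $\PP^n=(\PP^1)^n/\SG_n$ and we list its singularities for $n=3$ and $n=4$. Section~\ref{sec:s3} deals with the group $\SG_3$, and so with surfaces. Our main result is the following.

\begin{theorem}\label{theo:nodes}
Let $d\ge 1$ and $\delta$ be integers such that
$$0\le\delta\le\frac{7}{16}\,d^3-8\,d^{5/2}.$$
Then there is a surface of degree $d$ in $\PP^3(\CC)$ with exactly $\delta$ singular points, all of which are nodes.
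\end{theorem}

Miyaoka~\cite{miyaoka} proved that $\mu_3(d)\le\frac49d(d-1)^2$ for $d\ge4$, and $\frac7{16}=\frac{63}{64}\cdot\frac49$. So, although $\mu_3(d)$ is unknown, every integer from $0$ to $0.98\,\mu_3(d)$ belongs to $\NC_3(d)$ when $d$ is large. In the same section, we treat question~(b).

\begin{theorem}\label{theo:aj}
Let $J\ge 1$ and $d\ge 900\,J^4$. Let $\delta_1,\dots,\delta_J$ be non-negative integers such that
$$\sum_{j=1}^J(j+1)\,\delta_j\le\frac{d^2(d-1)}{2}.$$
Then there is a surface of degree $d$ in $\PP^3(\CC)$ whose singularities are exactly $\delta_1A_1+\cdots+\delta_JA_J$.
\end{theorem}

This should be compared with the necessary condition of~\cite{miyaoka}, namely
$$\sum_{j=1}^J\Bigl(j+1-\frac1{j+1}\Bigr)\delta_j\le\frac23\,d(d-1)^2.$$
By Theorem~\ref{theo:aj}, this condition becomes sufficient, for $d\ge900J^4$, once its right-hand side is multiplied by $9/16$.

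In Section~\ref{sec:separated} we turn to question~(c), using equations with separated variables.

\begin{theorem}\label{theo:all}
Let $n\ge3$. There is a constant $C_n$ such that, for all integers $d\ge1$ and $\delta$ with
$$0\le\delta\le\frac1{2^n}\binom{n}{\lfloor n/2\rfloor}\,d^n-C_n\,d^{n-1/2},$$
some real hypersurface of degree $d$ in $\PP^n(\CC)$ has exactly $\delta$ singular points, all of which are real nodes.
\end{theorem}

Lastly, the group $\SG_4$ is used in Section~\ref{sec:s4} to go further for complex threefolds.

\begin{theorem}\label{theo:threefolds}
There is a constant $C$ such that, for all $d\ge1$, the set $\NC_4(d)$ contains every integer $\delta$ with
$$0\le\delta\le\frac5{12}\,d^4-C\,d^{7/2}.$$
\end{theorem}

Table~\ref{table} compares the coefficients of $d^n$ in these results with the earlier ones and with the upper bounds of Miyaoka~\cite{miyaoka} and Varchenko~\cite{varchenko}. We do not reach these upper bounds, and we do not decide whether $\NC_n(d)$ has gaps near $\mu_n(d)$. An Appendix gives the proof of a classical fact on permutations which is needed in Section~\ref{sec:prelim}.

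\begin{table}[ht]
\renewcommand{\arraystretch}{1.5}
$$\begin{array}{|c|c|c|c|}
\hline
n & \text{no gap, by \cite{shustin-westenberger}} & \text{no gap, this paper} & \text{upper bound}\\
\hline
3 & 1/6 & 7/16 & 4/9\\
4 & 1/24 & 5/12 & 11/24\\
n\to\infty & 1/n! & \sim\sqrt{2/(\pi n)} & \sim\sqrt{6/(\pi n)}\\
\hline
\end{array}$$
\caption{Leading coefficients for nodal hypersurfaces in $\PP^n(\CC)$}\label{table}
\end{table}

\medskip

\noindent{\bf Conventions and notation.}
A node is a singular point with non-degenerate Hessian, that is, a singularity of type $A_1$. A critical point of a rational function has {\it order} $j$ if the function has local degree $j+1$ at this point, and it is {\it simple} if $j=1$. It {\it lies over} $\lambda$ if the function takes the value $\lambda$ there. We fix a primitive cube root of unity $\omega$ and we set
$$h=\Bigl\lfloor\frac{d-1}{2}\Bigr\rfloor .$$

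\section{Preliminaries on critical values}\label{sec:prelim}

\subsection{Rational functions}
A {\it datum} (of degree $d$) is a finite subset $\Lambda$ of $\CC$ together with, for each $\lambda\in\Lambda$, a possibly empty list of positive integers $j_1,\dots,j_r$ such that
\begin{equation}\label{eq:fit}
(j_1+1)+\cdots+(j_r+1)\le d.
\end{equation}
We read this as a request for $r$ critical points over $\lambda$, of orders $j_1,\dots,j_r$. The {\it weight} of the datum is the sum of all the orders in all the lists.

\begin{lemma}\label{lem:cover}
Let $d\ge2$. Consider two data with disjoint underlying sets and with weights $w,w'\le d-1$, and choose $2d-2-w-w'$ further distinct complex numbers. Then there is a rational function of degree $d$ whose critical points are exactly those requested by the two data, together with one simple critical point over each of the further numbers. In particular, its poles are simple.
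\end{lemma}

\begin{proof}
By sharing the further numbers between the two data, we may assume that $w=w'=d-1$. Each list determines a cycle type in $\SG_d$, with non-trivial cycles of lengths $j_1+1,\dots,j_r+1$. By Proposition~\ref{pro:cycle}, each datum gives a sequence of permutations of the required types whose product is a $d$-cycle. After conjugating the second sequence, the two products are inverse to each other. The concatenated sequence has product $1$ and generates a transitive group.

By Riemann's existence theorem, it is the monodromy of a connected covering of $\PP^1(\CC)$ of degree $d$, branched at the given points only. The total ramification is $2d-2$, so the covering curve has genus $0$.
\end{proof}

\subsection{Blocks}\label{sub:blocks}
Let $G$ be the multiplicative group $\CC^\times$ or the additive group $\RR$; we use multiplicative notation in this subsection. Let $H$ be a countable subgroup of $G$. A {\it block} of size $r\ge2$ is a tuple $(v_1,\dots,v_r)\in G^r$ whose product belongs to $H$.

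Consider finitely many blocks, and finitely many other elements of $G$, called {\it free values}. We say that this system is {\it generic} if the free values, together with all the entries of the blocks except the last entry of each block, are $\ZZ$-linearly independent in $G/H$.

\begin{lemma}\label{lem:blocks}
The following statements hold.
\begin{itemize}
\item[(a)] Any system can be approximated by generic ones, without changing the product of any block.
\item[(b)] In a generic system, the entries and the free values are pairwise distinct and do not belong to $H$.
\item[(c)] Consider a product of entries, free values and elements of $H$, with repetitions allowed. If the system is generic and the product lies in $H$, then no free value occurs in it, and any two entries of the same block occur the same number of times.
\end{itemize}
\end{lemma}

\begin{proof}
For~(a), choose the elements which have to be independent one after the other. Each of them only has to avoid a countable set. The last entry of each block is then determined by the product.

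In $G/H$, the last entry of a block is the inverse of the product of the other ones. Statements~(b) and~(c) follow by comparing exponents in the free abelian group generated by the independent elements.
\end{proof}

A block $(v_1,\dots,v_r)$ will be said to have {\it multiplicities} $(a_1,\dots,a_r)$ when we request $a_i$ critical points over $v_i$ for each $i$. There are then $a_1\cdots a_r$ ways of choosing one critical point over each entry. We allow $a_i=0$.

\subsection{Digits}
The multiplicities will be read off from the following expansion.

\begin{lemma}\label{lem:digits}
Let $s$ and $w_0,\dots,w_{r+1}$ be positive integers such that $w_0=1$ and $w_{i+1}\le s^2w_i$ for $0\le i\le r$. Every integer $e$ with $0\le e<w_{r+1}$ can be written as
$$e=\sum_{i=0}^r(sp_i+q_i)\,w_i,$$
where $p_i$ and $q_i$ belong to $\{0,\dots,s-1\}$.
\end{lemma}

\begin{proof}
Divide $e$ by $w_r$, then the remainder by $w_{r-1}$, and so on down to $w_0$. Each quotient is less than $s^2$, and so has two digits in base $s$.
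\end{proof}

\section{The groups $\SG_3$ and $\SG_4$}\label{sec:sym}

\hypo{In this section, $n\in\{3,4\}$ and $R=A/B$ is a rational function of degree $d\ge2$ with simple poles. Here $A$ and $B$ are coprime binary forms of degree $d$.}

\subsection{Equations}
We identify the quotient $(\PP^1)^n/\SG_n$ with the projective space $\PP^n$ of binary forms $Q$ of degree $n$, and we set
$$X_R=\{[Q]\in\PP^n~|~\Res(Q,A)=\Res(Q,B)\}.$$
This is a hypersurface of degree $d$. It is the inverse image of a hyperplane under the $n$-th symmetric power of $R$ (see~\cite{ghk} for these endomorphisms of $\PP^n$).

The resultant can be factorized in two ways. First, if $x_1,\dots,x_n$ are the roots of $Q$, then
\begin{equation}\label{eq:norm}
\frac{\Res(Q,A)}{\Res(Q,B)}=R(x_1)\cdots R(x_n).
\end{equation}
Secondly, for $a\in\PP^1$, let $\ell_a$ be the linear form $Q\mapsto Q(a)$, which is defined up to a scalar. Then, up to non-zero constants,
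\begin{equation}\label{eq:planes}
\Res(Q,A)=\prod_{A(a)=0}\ell_a^{\,m_a}\qquad\text{and}\qquad\Res(Q,B)=\prod_{B(b)=0}\ell_b,
\end{equation}
where $m_a$ is the multiplicity of $a$ as a zero of $A$.

\subsection{Singularities}
We call {\it relation} an effective divisor $x_1+\cdots+x_n$ on $\PP^1$ which is contained in the ramification divisor of $R$ and satisfies
$$R(x_1)\cdots R(x_n)=1.$$
Thus a critical point of order $j$ occurs at most $j$ times in a relation. We view relations as points of $\PP^n$.

\begin{pro}\label{pro:sing}
Let $Z\subset X_R$ be the locus where both resultants vanish.
\begin{itemize}
\item[(a)] The singular points of $X_R\setminus Z$ are the relations. If a relation consists of $n$ distinct points of orders $j,1,\dots,1$, then it is a singularity of type $A_j$.
\item[(b)] Assume that $n=3$. Each critical point of order $j$ over $0$ gives $\binom d2$ singularities of type $A_j$ of $X_R$ lying on $Z$, and $X_R$ has no other singular point on $Z$.
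\item[(c)] Assume that $n=4$ and that $0$ is not a critical value of $R$. Then the singular points of $X_R$ lying on $Z$ are $\binom d2^2$ nodes.
\end{itemize}
\end{pro}

\begin{proof}
(a) Let $[Q_0]\in X_R\setminus Z$, so that $R$ takes finite non-zero values at the roots of $Q_0$. Choose an affine coordinate $t$ on $\PP^1$ in which these roots are finite, and work in the chart of monic polynomials. Let $U$ be a union of small disjoint closed discs centered at the distinct roots of $Q_0$, and let $g$ be a determination of $\log R$ near $U$. For $Q$ close to $Q_0$, we set
$$\varphi(Q)=g(x_1)+\cdots+g(x_n)=\frac1{2\pi i}\int_{\partial U}g\,\frac{Q'}{Q}\,dt.$$
This function is holomorphic and, by~\eqref{eq:norm}, the equation of $X_R$ near $[Q_0]$ is a unit times $\varphi-\varphi(Q_0)$. If $P$ is a polynomial of degree less than $n$, then
$$d\varphi_{Q_0}(P)=\frac1{2\pi i}\int_{\partial U}g\,\Bigl(\frac{P}{Q_0}\Bigr)'dt=-\frac1{2\pi i}\int_{\partial U}\frac{g'P}{Q_0}\,dt.$$
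By Hermite interpolation, we can prescribe the first $\nu$ Taylor coefficients of $P$ at each root of multiplicity $\nu$ of $Q_0$. So the last integral vanishes for all $P$ if and only if $g'/Q_0$ has no pole in $U$. As $g'=R'/R$, this means that $[Q_0]$ is a relation.

If the roots of $Q_0$ are distinct, then $x_1,\dots,x_n$ are local coordinates on $\PP^n$. If moreover they are critical points of orders $j,1,\dots,1$, then a change of each coordinate separately turns $\varphi-\varphi(Q_0)$ into $z_1^{j+1}+z_2^2+\cdots+z_n^2$.

\medskip

(b) and (c). Let $[Q_0]\in Z$. The forms $\ell_a$, for $a$ running over the distinct roots of $Q_0$, are linearly independent and so give part of a system of local coordinates at $[Q_0]$. By~\eqref{eq:planes}, the local equation of $X_R$ is
$$u\prod_{A(a)=Q_0(a)=0}\ell_a^{\,m_a}=\prod_{B(b)=Q_0(b)=0}\ell_b,$$
where $u$ is a unit. The two monomials are non-constant and involve disjoint sets of coordinates. Hence $[Q_0]$ is singular if and only if both have degree at least $2$.

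For $n=3$, this happens exactly when the roots of $Q_0$ are two distinct poles $b$, $b'$ and a multiple zero $a$ of $R$. The equation is then $u\ell_a^{\,m_a}=\ell_b\ell_{b'}$, which is of type $A_{m_a-1}$. In the situation of~(c), it happens exactly when the roots are two distinct poles and two distinct zeros. The equation is then $u\ell_a\ell_{a'}=\ell_b\ell_{b'}$, which defines a node.
\end{proof}

\begin{remark}
Let $d=3$ and assume that $R$ has four simple critical points. If one critical value is $0$ and the three others have product $1$, the surface $X_R$ has $3+1$ nodes: it is the Cayley cubic. If the four critical values have product $1$, the threefold $X_R$ has $9+1$ nodes: it is the Segre cubic.
\end{remark}

\section{The group $\SG_3$}\label{sec:s3}

\hypo{Throughout this section, $n=3$. Blocks are taken in $\CC^\times$, with respect to the subgroup $H$ generated by $\omega$ and $2$.}

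\subsection{Counters}
By Proposition~\ref{pro:sing}(b), the zeros of $R$ produce singular points in packets of size $\binom d2$. We explain here how to produce a remainder.

Fix positive integers $m$ and $s$ such that
\begin{equation}\label{eq:ms}
m\le s^2\qquad\text{and}\qquad\binom d2\le s^2m.
\end{equation}
We use one of the following two {\it bases}, each of which has a distinguished value $\rho$:
\begin{itemize}
\item[(I)] $m$ simple critical points over each of $1$, $\omega$, $\omega^2$, and $\rho=1$;
\item[(II)] $m$ simple critical points over $2$, and $\rho=2$.
\end{itemize}

Let $j\ge1$ and $0\le e<\binom d2$. By~\eqref{eq:ms} and Lemma~\ref{lem:digits}, we can write
$$e=(sp_1+q_1)\,m+sp_0+q_0,\qquad 0\le p_0,q_0,p_1,q_1<s.$$
The {\it counter of type $(j,e)$} consists of the following four blocks:
$$\renewcommand{\arraystretch}{1.3}
\begin{array}{|l|c|c|c|c|}
\hline
\text{size} & 2 & 2 & 3 & 3\\
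\text{product} & \rho^{-1} & \rho^{-1} & 1 & 1\\
\text{multiplicities} & (s,p_1) & (1,q_1) & (1,s,p_0) & (1,1,q_0)\\
\hline
\end{array}$$
In each block, the critical points over the first entry have order $j$, and the other ones are simple. The weight of the counter is therefore
\begin{equation}\label{eq:weight}
j(s+3)+s+1+p_0+q_0+p_1+q_1\le j(s+3)+5s-3.
\end{equation}

\begin{pro}\label{pro:count}
Let $R$ be a rational function of degree $d$ whose critical points are the following:
\begin{itemize}
\item $k_j$ points of order $j$ over $0$, for $1\le j\le J$;
\item those of one of the two bases;
\item those of a counter of type $(j,e_j)$, for $1\le j\le J$;
\item simple points lying over free values.
\end{itemize}
Assume that the blocks and the free values form a generic system. Then $X_R$ has singularities
$$\tau A_1+\sum_{j=1}^J\Bigl(k_j\binom d2+e_j\Bigr)A_j,$$
where $\tau=m^3+3\binom m3$ for the base~{\rm(I)} and $\tau=0$ for the base~{\rm(II)}.
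\end{pro}

\begin{proof}
The poles of $R$ are simple, so Proposition~\ref{pro:sing} applies. The singular points on $Z$ give the terms $k_j\binom d2A_j$, and it remains to list the relations. They contain no point over $0$. Since a relation has only three terms, Lemma~\ref{lem:blocks}(c) leaves three possibilities.
\begin{itemize}
\item The three points belong to the base. They are then distinct, because they are simple. For the base~(II), their values have product $8$, so there is no such relation. For the base~(I), the three values must be all different or all equal. This gives $m^3+3\binom m3$ nodes.

\item Two points lie over the two entries of a block of size $2$, and the third one belongs to the base. It must then be one of the $m$ points over $\rho$. The counter of type $(j,e_j)$ has $(sp_1+q_1)m$ relations of this kind.

\item The three points lie over the three entries of a block of size $3$. The counter of type $(j,e_j)$ has $sp_0+q_0$ relations of this kind.
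\end{itemize}
In the last two cases, the three points are distinct and have orders $j,1,1$. So the counter of type $(j,e_j)$ gives exactly $e_j$ singular points, all of type $A_j$.
\end{proof}

\subsection{Nodes}
We now prove Theorem~\ref{theo:nodes}. The range for $\delta$ is empty unless $\sqrt d\ge128/7$, so we may assume that $d\ge335$. We set
$$s=\lceil\sqrt{2d}\,\rceil,\qquad m=h-3s\qquad\text{and}\qquad\varepsilon=3\sqrt{2d}+4.$$
Since $\varepsilon\le d/4$ for $d\ge335$, we have
$$\frac d4\le\frac d2-\varepsilon\le m\le\frac d2.$$
In particular,~\eqref{eq:ms} holds. Let
$$\tau_0=m^3+3\binom m3=\frac32m^3-\frac32m^2+m.$$
As $m^3\ge\frac18d^3-\frac34\varepsilon d^2$, we get
$$\frac3{16}d^3-\frac98\varepsilon d^2-\frac38d^2\le\tau_0\le\frac3{16}d^3.$$
We also have $h\binom d2\ge\frac14d^3-\frac34d^2$ and $\varepsilon+1\le5\sqrt d$. Therefore
\begin{equation}\label{eq:range}
\tau_0\le h\binom d2\qquad\text{and}\qquad\tau_0+h\binom d2\ge\frac7{16}d^3-\frac98(\varepsilon+1)d^2\ge\delta.
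\end{equation}

If $\delta\ge\tau_0$, we take the base~(I) and $\tau=\tau_0$. Otherwise, we take the base~(II) and $\tau=0$. In both cases,~\eqref{eq:range} allows us to write
$$\delta=\tau+k\binom d2+e,\qquad\text{with}\quad0\le k\le h\quad\text{and}\quad0\le e<\binom d2.$$

The first datum consists of $k$ simple critical points over $0$ and of the $m$ points over $\rho$. Its weight is at most $2h\le d-1$. The second datum consists of the rest of the base and of a counter of type $(1,e)$. By~\eqref{eq:weight}, its weight is at most $2m+6s=2h\le d-1$. At most $h$ points, all simple, are requested over any value, so~\eqref{eq:fit} holds.

By Lemma~\ref{lem:blocks}, we can choose the blocks and the required number of free values so that they form a generic system, and all the values involved are then distinct. Lemma~\ref{lem:cover} provides a rational function $R$ as in Proposition~\ref{pro:count}, with $J=1$. The singularities of $X_R$ are $\delta$ nodes, and Theorem~\ref{theo:nodes} is proved.\qed

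\subsection{Singularities of type $A_j$}
We now prove Theorem~\ref{theo:aj}. We take the base~(II), with
$$m=\lfloor d/2\rfloor\qquad\text{and}\qquad s=\lceil\sqrt d\,\rceil.$$
Then~\eqref{eq:ms} holds, because $\binom d2\le dm$. For $1\le j\le J$, write $\delta_j=k_j\binom d2+e_j$ with $0\le e_j<\binom d2$. The assumption on the $\delta_j$'s gives
$$\sum_{j=1}^J(j+1)k_j\le d.$$
Hence the request for $k_j$ points of order $j$ over $0$, for all $j$, is a datum of weight at most $d-1$.

The second datum consists of the base and of a counter of type $(j,e_j)$ for each $j$. It satisfies~\eqref{eq:fit}, since $2m\le d$ and $(J+1)s\le d$. As $s\ge3$, each counter has weight at most $7Js$ by~\eqref{eq:weight}. Using $s\le2\sqrt d$ and $30J^2\le\sqrt d$, we see that this datum has weight at most
$$\frac d2+14J^2\sqrt d\le\frac{29}{30}\,d\le d-1.$$
Lemmas~\ref{lem:blocks} and~\ref{lem:cover} provide a rational function $R$ as in Proposition~\ref{pro:count}. The surface $X_R$ has singularities $\delta_1A_1+\cdots+\delta_JA_J$, as required.\qed

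\section{Separated variables}\label{sec:separated}

\hypo{Throughout this section, $n\ge3$ is fixed and $l=\lfloor n/2\rfloor$. Blocks are taken in the additive group $\RR$, with respect to $H=\ZZ$.}

\subsection{Equations and singularities}
We shall use the following theorem of Davis~\cite{davis}: if $y_1,\dots,y_{d-1}$ are real numbers whose successive differences are non-zero and alternate in sign, then there is a real polynomial of degree $d$ with real critical points $t_1<\cdots<t_{d-1}$ at which it takes the values $y_1,\dots,y_{d-1}$.

Call a real number {\it low} if it is less than $1/2$ and {\it high} if it is greater than $1/2$. Any list of $h$ low numbers and $d-1-h$ high numbers, with repetitions allowed, can be arranged so that low and high terms alternate. So it is the list of critical values of a real polynomial of degree $d$ whose critical points are real and simple. Note that $d-1-h\ge h$.

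Given such polynomials $P_1,\dots,P_n$, let $Y$ be the closure in $\PP^n(\CC)$ of the affine hypersurface
$$P_1(x_1)+\cdots+P_n(x_n)=l.$$
For suitably normalized Chebyshev polynomials, this is Chmutov's hypersurface~\cite{agv}. The section of $Y$ by the hyperplane at infinity is a smooth diagonal hypersurface, so $Y$ is smooth along it. Therefore the singular points of $Y$ are the tuples of critical points whose values add up to $l$. They are all real nodes.

\subsection{Counting the nodes}
We now prove Theorem~\ref{theo:all}. By enlarging $C_n$, we may assume that $d$ is large. We set
$$s=\lceil\sqrt{2^nd}\,\rceil\qquad\text{and}\qquad m=h-2(n-1)s\ge1.$$
Since $m=d/2-O(\sqrt d)$, it is enough to realize every $\delta\le\binom nlm^n$. Let
$$u_1=\binom nlm^{n-1}\qquad\text{and}\qquad u_r=\binom{n-r}{\max(l-r,0)}\,m^{n-r}\quad\text{for }2\le r\le n.$$
Then $u_n=1$ and $u_{r-1}\le2^nm\,u_r\le s^2u_r$. By Lemma~\ref{lem:digits}, we can write
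\begin{equation}\label{eq:delta}
\delta=ku_1+\sum_{r=2}^n(sp_r+q_r)\,u_r,\qquad0\le k\le m,\quad0\le p_r,q_r<s.
\end{equation}

Let $\eta_i=1$ for $i\le l$ and $\eta_i=0$ for $i>l$. We prescribe the critical values as follows.
\begin{itemize}
\item Over each of $0$ and $1$, the polynomial $P_1$ has $k$ critical points and each of $P_2,\dots,P_n$ has $m$ critical points.

\item For $2\le r\le n$, we take two blocks of size $r$, close to $(\eta_1,\dots,\eta_r)$ and with sum $\eta_1+\cdots+\eta_r$. Their multiplicities are $(s,p_r,1,\dots,1)$ and $(1,q_r,1,\dots,1)$. The points over the $i$-th entry of a block are critical points of $P_i$.

\item The remaining critical points lie over free values, close to $0$ or to $1$.
\end{itemize}
The first two items require at most $m+2(n-1)s=h$ low values and at most $h$ high values from each polynomial. So each list can be completed as in the third item. By Lemma~\ref{lem:blocks}(a), we may assume that the resulting system is generic.

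Consider a node $(x_1,\dots,x_n)$ of $Y$. By Lemma~\ref{lem:blocks}(c), it involves no free value, and if it involves one entry of a block then it involves all of them. As the first entry of every block belongs to $P_1$, at most one block is involved.

If no block is involved, then exactly $l$ of the values are equal to $1$ and the others are $0$. This gives $ku_1$ nodes. If a block of size $r$ is involved, then $x_1,\dots,x_r$ lie over its entries, while $x_{r+1},\dots,x_n$ lie over $0$ or $1$, with values adding up to $\max(l-r,0)$. There are $u_r$ choices for these last points, so the two blocks of size $r$ give $(sp_r+q_r)u_r$ nodes. By~\eqref{eq:delta}, the hypersurface $Y$ has exactly $\delta$ nodes.\qed

\section{The group $\SG_4$}\label{sec:s4}

\hypo{Throughout this section, $n=4$. Blocks are taken in $\CC^\times$, with respect to $H=\{1,-1,i,-i\}$.}

We prove here Theorem~\ref{theo:threefolds}. We may again assume that $d$ is large. Theorem~\ref{theo:all} then covers all $\delta\le d^4/3$, so we assume that $\delta>d^4/3$.

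\subsection{The base}
The base now consists of $m$ simple critical points over each element of $H$. Let $\tau(m)$ be the number of $4$-element subsets of the base whose values have product $1$. There are $64m^4$ ordered quadruples with product $1$, of which $O(m^3)$ have a repeated point. Hence
$$\tau(m)=\frac83m^4+O(m^3).$$
Passing from $m$ to $m+1$ adds four points to the base. So, for $m<h$,
\begin{equation}\label{eq:step}
0\le\tau(m+1)-\tau(m)\le4\binom{4m+3}{3}<6d^3.
\end{equation}

We set $s=\lceil7\sqrt d\,\rceil$, $m_-=\lceil d/4\rceil$ and $m_+=h-5s$. Then
$$\binom d2^2+\tau(m_-)=\frac{25}{96}d^4+O(d^3)\qquad\text{and}\qquad\binom d2^2+\tau(m_+)=\frac5{12}d^4+O(d^{7/2}).$$
If $C$ is large enough, $\delta$ lies strictly between these two numbers. By~\eqref{eq:step}, there is an integer $m$ with $m_-\le m<m_+$ such that
$$\delta=\binom d2^2+\tau(m)+e\qquad\text{and}\qquad0\le e<6d^3.$$

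\subsection{The remainder}
We have $2m\le s^2$ and $6d^3\le2m^2s^2$. So Lemma~\ref{lem:digits} gives
$$e=(sp_2+q_2)\cdot2m^2+(sp_3+q_3)\cdot m+(sp_4+q_4),\qquad0\le p_r,q_r<s.$$
For $r\in\{2,3,4\}$, we take two blocks of size $r$, with multiplicities $(s,p_r,1,\dots,1)$ and $(1,q_r,1,\dots,1)$, all the critical points being simple. The blocks of size $2$ have product $i$, and the other ones have product $1$. Together, the six blocks have weight at most $9s+3\le10s$.

The first datum consists of the points over $\pm1$, and the second one of the points over $\pm i$ and of the six blocks. Both satisfy~\eqref{eq:fit} and have weight at most $2m+10s\le d-1$. We choose the blocks and the free values so that they form a generic system, and we let $R$ be the function given by Lemma~\ref{lem:cover}. Its critical points are simple and its critical values belong to $\CC^\times$. By Proposition~\ref{pro:sing}, the singularities of $X_R$ are $\binom d2^2$ nodes on $Z$, and one node for each relation.

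By Lemma~\ref{lem:blocks}(c), the values of a relation can be grouped into complete blocks and elements of $H$. They cannot form two blocks of size $2$, equal or not, for their product would be $-1$. The other cases are as follows.
\begin{itemize}
\item Four points of the base. This gives $\tau(m)$ relations.
\item A block of size $2$ and two points of the base. These two points lie over $1$ and $-i$, or over $-1$ and $i$. This gives $(sp_2+q_2)\cdot2m^2$ relations.
\item A block of size $3$ and a point over $1$. This gives $(sp_3+q_3)\cdot m$ relations.
\item A block of size $4$. This gives $sp_4+q_4$ relations.
\end{itemize}
So $X_R$ has $\binom d2^2+\tau(m)+e=\delta$ nodes, and Theorem~\ref{theo:threefolds} is proved.\qed

\appendix

\section{Factorizations of a cycle}

For $\sigma\in\SG_d$, let $v(\sigma)$ be $d$ minus the number of cycles of $\sigma$, fixed points included. It depends only on the conjugacy class of $\sigma$. The following result goes back to Thom~\cite{thom}; see also~\cite{eks}. We include the usual argument by plane trees.

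\begin{pro}\label{pro:cycle}
Let $K_1,\dots,K_r$ be conjugacy classes of $\SG_d$ such that $v(K_1)+\cdots+v(K_r)=d-1$. Then there exist $\sigma_i\in K_i$ such that $\sigma_1\cdots\sigma_r$ is a $d$-cycle.
\end{pro}

\begin{proof}
It is enough to prove the following: if $\sigma\in\SG_d$ and if $K$ is a class with $v(\sigma)+v(K)\le d-1$, then $v(\sigma\sigma')=v(\sigma)+v(K)$ for some $\sigma'\in K$. Indeed, the $\sigma_i$'s can then be chosen one after the other.

The cycle types of $\sigma$ and $K$ are two partitions of $d$ with at least $d+1$ parts in total. We claim that any two such partitions are the lists of degrees of the black and of the white vertices of a bipartite forest. We argue by induction on $d$. As the parts add up to $2d$, one of them equals $1$; say it is white. If all the black parts equal $1$, a union of stars will do. Otherwise, remove this white part and subtract $1$ from a black part which is at least $2$. We get two partitions of $d-1$ with at least $d$ parts in total, hence a forest, to which we attach a white leaf. This proves the claim.

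Embed the forest in the plane and number its $d$ edges. The rotations around the black vertices and around the white vertices are permutations of the two required types, and we may choose the numbering so that the first one is $\sigma$. Let $\sigma'$ be the second one. A plane tree has a single face, so $\sigma\sigma'$ has one cycle for each connected component. The forest has $2d-v(\sigma)-v(K)$ vertices and $d$ edges, hence $d-v(\sigma)-v(K)$ components. So $v(\sigma\sigma')=v(\sigma)+v(K)$.
\end{proof}

\end{document}
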